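# The Kodaira problem fails for normal surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a compact Kähler surface with Gorenstein log canonical singularities and semiample canonical class, none of whose small deformations is projective. Thus Kodaira's approximation theorem does not extend to normal surfaces, and the log canonical version of Peternell's conjecture, recently disproved in dimension 13, fails already in dimension 2. We also construct a normal compact Kähler surface which is not homeomorphic to any algebraic variety. Both surfaces arise by contracting curves on a projective surface, and in both the obstruction is a divisor class of infinite order on a contracted curve.

## 1 Introduction

Kodaira proved that every smooth compact Kähler surface becomes projective after an arbitrarily small deformation. In this article we show that this is false for normal surfaces, and that the obstruction can even be topological. There are two constructions, which have only Lemmas 2.2 and 4.1 in common. Section 2 describes the log canonical example and Section 3 the topological one. Their main properties are proved in Section 4.

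### 1.1 Introduction to the problem

A normal complex space is *Kähler* if its smooth locus carries a Kähler form which, near every point of the space, has a potential extending to a smooth strictly plurisubharmonic function under a local embedding. An *algebraic approximation* of a compact space $X$ is a proper flat deformation $\mathcal X\to(B,0)$ of $X$ such that $0$ is in the closure of the set of $b$ with $X_b$ projective [HP17, Definition 6.4], [HW26, Definition 1.1]. The Kodaira problem asks which Kähler spaces have one. For surfaces it reads as follows.

**Question 1.1.** Does every normal compact Kähler surface have an algebraic approximation?

**Question 1.1′.** Is every normal compact Kähler surface homeomorphic to a projective surface?

A Moishezon Kähler space with rational singularities is projective [Nam02], but this fails for worse singularities [Moi75]. The standard example shows why non-projectivity alone answers neither question.

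**Example 1.2.** Blow up ten very general points of a smooth plane cubic and contract the strict transform of the cubic. The resulting surface is not projective, but it is Kähler (Lemma 4.1). However, the ten points can be moved slightly to torsion points of the cubic, and then the contraction is projective; cf. [Kol21, Example 6].

We show that the answer to both questions is negative.

**Theorem 1.3.** *There is a normal compact Kähler surface $X$, bimeromorphic to $\mathbb P^2$, such that*

1. *$X$ is Gorenstein and log canonical: one singular point is a cusp and the others are simple elliptic;*
2. *$K_X$ is semiample and big;*
3. *$X$ has no algebraic approximation.*

**Theorem 1.4.** *There is a simply connected normal compact Kähler surface $Y$, whose singularities are cones over smooth curves, which is not homeomorphic to any complex algebraic variety. Every small deformation of $Y$ is homeomorphic to $Y$.*

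**Corollary 1.5.** *In every dimension $n\ge2$ there is a compact Kähler variety with Gorenstein log canonical singularities and no algebraic approximation.*

The Kodaira problem has a long history. For manifolds the answer is positive in dimension 2 [Kod63a], [Buc08] and in dimension 3, where Lin [Lin24] also allows rational singularities. It is negative in every dimension at least 4, where Voisin [Voi04] found topological obstructions. Peternell conjectured a positive answer for minimal models [Gra18, Conjecture 1.2]. This was proved for klt spaces with numerically trivial canonical class in [BGL22], and for canonical singularities and nef canonical class by Hacon and Wang [HW26].

Two recent counterexamples are closest to ours. Hacon and Wang [HW26, Theorem 1.3] found a 13-dimensional log canonical Kähler variety with trivial canonical bundle and no algebraic approximation. Jiang [Jia26] found a non-normal threefold in Fujiki's class $\mathcal C$, with normal crossings and nef canonical bundle, which has none. To our knowledge, all previous normal Kähler counterexamples have dimension at least 4. Theorem 1.3 has the smallest possible dimension, although its canonical class is big rather than trivial. Our surfaces are Moishezon, so they say nothing about approximation by *Moishezon* fibres, which is the notion used in [Jia26].

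Non-projective log canonical surfaces with semiample canonical class appear in [FMS26], and a general criterion for a normal surface to be Kähler is due to Fujiki [Fuj83]. We exploit a gap between the two properties. An ample bundle must be *trivial* on each contracted curve, whereas for a Kähler metric it suffices to have a suitable bundle which is *unitary flat* there. To prevent deformations from closing this gap we use rigid incidence configurations, in the tradition of von Staudt, Mnëv and Vakil [Vak06]. We also use singularities which can only deform equisingularly; rigid cones play a similar role in [HW26].

## 2 Algebraic approximation in the *log canonical* setting

### 2.1 Anchored sets

**Definition 2.1.** Let $P_0,\dots,P_d$, $d\ge2$, be a basis of a vector space $V$, and let $N\ge1$. The *grid* of size $N$ in $\mathbb P(V)$ consists of the *lattice points*
$$[P_0+u_1P_1+\dots+u_dP_d],\qquad u\in\{0,\dots,N\}^d,$$
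together with the points $[P_i]$ and $[P_i+P_j]$ for distinct $i,j\geq 1$. A finite set $\mathcal G\subseteq\mathbb P(V)$ is *anchored* if it contains a grid, and each of its other points lies on two distinct lines which each contain two lattice points.

Note that a line contains at most $N+1$ lattice points.

**Lemma 2.2.** *Let $\mathcal G$ be anchored, and let $f:\mathcal G\to\mathbb P(V')$ be an injective map taking collinear triples to collinear triples. If $f[P_0],\dots,f[P_d]$ are linearly independent, then $f$ extends uniquely to a linear embedding of $\mathbb P(V)$.*

*Proof.* Write $f[P_i]=[v_i]$, and denote lattice points by $u$. The points $u$, $u+e_i$, $[P_i]$ are collinear. By induction $f(u)=[v_0+\sum_k\xi_k(u)v_k]$, where $\xi(u+e_i)-\xi(u)$ is a non-zero multiple of $e_i$. Hence $\xi_k$ depends only on $u_k$.

We have $f[P_i+P_j]=[v_i+c_{ij}v_j]$ with $c_{ij}\ne0$. Collinearity of $u$, $u+e_i+e_j$, $[P_i+P_j]$ gives
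$$\xi_j(u_j+1)-\xi_j(u_j)=c_{ij}\bigl(\xi_i(u_i+1)-\xi_i(u_i)\bigr)\quad\text{for all }u_i,u_j<N.$$
So each $\xi_i$ has constant increments. After rescaling the $v_i$ we get $\xi(u)=u$ and $c_{ij}=1$. Thus $f$ is linear on the grid, and the images of the remaining points are determined as intersections of lines. Uniqueness holds because the grid contains a projective frame. ∎

### 2.2 Three real cubics

**Lemma 2.3.** *There are plane cubics $C_0,C_1,C_2$ defined over $\mathbb Q$ such that*

- (a) *$C_0$ and $C_2$ are smooth, and $C_1$ is irreducible with one node, whose tangents are not real;*
- (b) *$C_0$ meets each of $C_1,C_2$ in nine distinct real points;*
- (c) *$C_1\cap C_2$ consists of seven real points and two non-real points $z,\bar z$, and $z-\bar z$ has infinite order in $\operatorname{Pic}(C_2)$.*

*Proof.* Consider three reducible cubics:

- the union of three general real secant lines of the circle $(x-2)^2+y^2=2$;
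- the three lines $x(x^2-3y^2)=0$;
- the union of the circle and a general real line.

They intersect as required in (b) and (c), the non-real points being $(0,\pm i\sqrt2)$. This pattern persists under small real perturbations. Take for $C_1$ the curve $x(x^2-3y^2)=\varepsilon(x^2+y^2)$ with small $\varepsilon\in\mathbb Q_{>0}$. Take for $C_0,C_2$ nearby smooth cubics over $\mathbb Q$.

It remains to arrange infinite order. For $g\in\mathrm{PGL}_3(\mathbb R)$ near the identity, let $z_g$ be the point of $gC_1\cap C_2$ near $z$. For rational $g$, the point $z_g-\bar z_g$ of the Jacobian of $C_2$ has degree at most $72$ over $\mathbb Q$. By Northcott's theorem there are finitely many torsion points of such degree. If $z_g-\bar z_g$ were torsion for all rational $g$, it would therefore be constant, by continuity.

But $\mathrm{PGL}_3(\mathbb R)$ acts transitively on the non-real points of $\mathbb P^2$, so $z_g$ takes every value $w\in C_2$ near $z$. The class $w-\bar w$ is not constant, because $w$ varies holomorphically and $\bar w$ antiholomorphically. So we may replace $C_1$ by a suitable $gC_1$. ∎

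Choose a coordinate $t$ on the normalization of $C_1$ such that $t=0,\infty$ lie over the node and complex conjugation is $t\mapsto1/\bar t$. For divisors supported on the smooth locus put
$$\lambda\Bigl(\sum n_ix_i\Bigr)=\sum n_i\log|t(x_i)|.$$
The product $\prod t(x_i)^{n_i}$ identifies $\operatorname{Pic}^0(C_1)$ with $\mathbb C^*$. Hence $\lambda$ is a homomorphism $\operatorname{Pic}(C_1)\to\mathbb R$, and a bundle of degree zero is unitary flat iff $\lambda$ vanishes on it. Moreover $\lambda(\bar x)=-\lambda(x)$, and $\lambda(x)=0$ iff $x$ is real. In particular $\lambda$ vanishes on the class $H$ of a line.

### 2.3 The surface $X_p$

Let $V$ be the space of cubic forms. Choose an open convex cone $\mathcal U\subseteq V_{\mathbb R}$ around an equation of $C_0$, all of whose members are smooth and meet each of $C_1,C_2$ in nine distinct real points. Choose a rational basis $P_0,\dots,P_9$ of $V$ inside $\mathcal U$, and let $\Delta=\{\sum u_iP_i:u_i>0\}$.

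The real points lying on some member of $\Delta$ form a non-empty open subset of $\mathbb P^2(\mathbb R)$. In it choose rational points $x_1,\dots,x_{28}$ which lie on no sextic. Now select finitely many rational members of $\Delta$:

- for each $k$, nine linearly independent cubics through $x_k$;
- for each of $C_1,C_2$, two cubics on each of two distinct lines of $\mathbb P(V)$ through it.

After dividing $P_1,\dots,P_9$ by a suitable integer, all of these are lattice points of a grid of some size $N\ge7$. This grid lies in $\mathcal U$. Let $\mathcal G$ be its union with $\{C_1,C_2\}$. Then $\mathcal G$ is anchored.

Blow up $\mathbb P^2$ repeatedly at points lying on at least two strict transforms of members of $\mathcal G$, until these strict transforms are disjoint. Then blow up a smooth point $p$ of $C_1$ which lies on no other member. Call the result $\rho:S\to\mathbb P^2$. We use the following notation:

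- $I$ is the set of centres, including infinitely near ones;
- $E_i$ is the total exceptional divisor of $i\in I$;
- $D_G$ is the strict transform of $G\in\mathcal G$, and $I(G)$ is the set of centres on it.

The node of $C_1$ is not blown up, so
$$D_G\cong G,\qquad D_G\sim3H-\sum_{i\in I(G)}E_i,\qquad d_G:=-D_G^2=|I(G)|-9.$$

For $G'\ne G$, the set $I(G)\cap I(G')$ consists of the first $(G\cdot G')_x$ centres on $G$ above each point $x$. It therefore determines, and is determined by, the divisor $G'|_G$. Thus for distinct $G,G',G''\in\mathcal G$,
$$G,G',G''\text{ are collinear in }\mathbb P(V)\iff I(G)\cap I(G')=I(G)\cap I(G'').\tag{1}$$
At least $(N+1)^8\ge2^{24}$ lines join $G$ to other lattice points. So (1) gives $|I(G)|\ge24$, that is,
$$d_G\ge15.\tag{2}$$

Let $\pi:S\to X_p$ be the contraction of all the $D_G$, which exists by [Gra62]. It has one cusp, and its other singularities are simple elliptic. Hence it is Gorenstein and log canonical, and $\pi^*K_{X_p}=K_S+D$ with $D=\sum D_G$. Theorem 1.3 follows from the next statement.

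**Theorem 2.4.**

1. *$K_{X_p}$ is semiample and big.*
2. *There are non-real $p$ for which $X_p$ is Kähler.*
3. *If $p$ is not real, then $X_p$ has no algebraic approximation.*

*Proof of assertion 1.* We have
$$K_S+D\sim\sum_{i\notin I(C_1)}E_i+\sum_{G\ne C_1}D_G .$$
The left side has degree zero on each $D_G$. It has non-negative degree on each $\rho$-exceptional curve $F$: either $K_S\cdot F\ge0$, or $F$ is a $(-1)$-curve and meets $D$. So $K_S+D$ is nef.

It has positive degree on $E_i$ for every $i\notin I(C_1)$. Such $i$ exist, because a member of the grid meets $C_2$ in nine real points and only seven real points of $C_2$ lie on $C_1$. So $(K_S+D)^2>0$. Semiampleness follows from abundance for the log canonical pair $(S,D)$ [Fjt84]. ∎

Assertions 2 and 3 are proved in Subsection 4.2.

## 3 The *topological* incarnation of the question

### 3.1 A nodal quartic and an arrangement of lines

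For a plane quartic $C$ whose only singularity is a node $o$, write $\tilde C$ for the normalization and $\nu$ for the sum of the two points over $o$.

**Proposition 3.1.** *There are such a quartic $C$ and a finite set $\mathcal A$ of lines with the following properties.*

- (A1) *Every line of $\mathcal A$ meets $C$ in four distinct points.*
- (A2) *At least $17$ points of $C$ lie on two lines of $\mathcal A$.*
- (A3) *$\mathcal A$ is anchored in the dual plane, with a grid of size $N\ge17$.*
- (A4) *In $\operatorname{Pic}(\tilde C)\otimes\mathbb Q$, the class $\nu$ is not in the span of $H$ and the points of $C$ which lie on lines of $\mathcal A$.*

*Proof.* **Step 1: a family of quartics.** Let $T\subseteq\mathbb A^4\times\mathbb A^4$ be defined by $\sum a_i=\sum b_j=0$ and $\prod a_i=\prod b_j$. The substitution $b_1=ua_1$ turns the last equation into
$$a_1(a_2a_3-u^2b_2b_3)=ub_2b_3(b_2+b_3)-a_2a_3(a_2+a_3).$$
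Hence $T$ is geometrically irreducible and rational over $\mathbb Q$. Consider the quartics
$$\prod_i(1-a_ix)=\prod_j(1-b_jy).$$
Let $T^\circ\subseteq T$ be the open set where the $a_i$ are distinct and non-zero, likewise the $b_j$, and the only singularity is a node at the origin. These curves pass through the sixteen points $p_{ij}=(1/a_i,1/b_j)$, and through the four points $q_\zeta=[1:\zeta:0]$ at infinity, where $\zeta^4=1$. Put $q=q_1$.

For general $\alpha,\beta,\gamma$, the curve $x^4+\alpha x^2=y^4+\gamma y^3+\beta y^2$ belongs to this family. Via $w=x^2+\alpha/2$ it maps with degree two to
$$w^2=y^4+\gamma y^3+\beta y^2+\alpha^2/4.$$
The image of $2\nu-H$ is $2(P-P')$, where $P,P'$ are the points with $y=0$. Put $s=1/y$. The target becomes the double cover defined by $(\alpha^2/4)s^4+\beta s^2+\gamma s+1$, with $P,P'$ over $s=\infty$. Up to scaling this is a general quartic without cubic term, and such quartics represent all genus one curves with two distinct marked points. So $P-P'$ has infinite order for very general parameters. Therefore $2\nu-H$ has infinite order on the generic member over $T$.

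The group $\mathfrak S_4\times\mathfrak S_4\times\mu_4$ acts on the family: it permutes the $a_i$, permutes the $b_j$, and sends $(b,y)$ to $(\zeta b,\zeta^{-1}y)$. It fixes $\nu$ and $H$, and permutes the sections $p_{ij}$ transitively, and also the $q_\zeta$. We have $\sum p_{ij}\sim4H$ and $\sum q_\zeta\sim H$. Averaging over the group therefore shows that, on the generic member,
$$\nu\notin W:=\operatorname{span}_{\mathbb Q}(H,\,q,\,p_{ij}).\tag{3}$$

Néron's theorem states that, for an abelian variety over a rational function field over $\mathbb Q$, specialization of rational points is injective outside a thin set [Ser89, §11.1]. Apply it to the Jacobian, using $q$ as base point. We get a member $C$, with parameters in $T^\circ(\mathbb Q)$, for which (3) holds.

**Step 2: the lines.** Take the eight lines $x=1/a_i$ and $y=1/b_j$. Add two rational lines through $q$ whose three other points on $C$ form a single Galois orbit; they exist by Hilbert's irreducibility theorem. These ten *special* lines give (A2).

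The monodromy group of the line sections of $C$ is $\mathfrak S_4$. So Hilbert's theorem gives a rational line $y=m_0x+c_0$ whose section has Galois group $\mathfrak S_4$. By Chebotarev's theorem, the quartic polynomial defining this section is irreducible modulo some prime $l$. Then every line $y=mx+c$ with $(m,c)\in(m_0,c_0)+l\mathbb Z^2$ meets $C$ in a single Galois orbit of four points.

Put $P_0=y-m_0x-c_0$. Choose equations $P_1,P_2$ of two vertical special lines, with coefficients in $l\mathbb Z$, such that $P_1+P_2$ defines a third. Consider the points $[P_0+uP_1+vP_2]$, $u,v\in\mathbb Z$, of the dual plane. A rational line through one of them contains infinitely many. So each of the other seven special lines lies, in the dual plane, on two lines containing two such points each. After shifting $P_0$, all the points used lie in a grid of size $N\ge17$.

Let $\mathcal A$ be the union of this grid and the special lines. Then (A1) and (A3) hold. Every Galois orbit of points of $C$ on a line of $\mathcal A$ has its sum in $W$. Averaging a relation violating (A4) over the Galois group would contradict (3). ∎

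### 3.2 The surface $Y$

In this part, $S$, $I$, $E_i$ and $D$ refer to a new surface. Let $A$ be an abelian surface with a very ample bundle $L$, and put $e=L^2\geq 10$. Let $\varphi:A\to\mathbb P^2$ be a finite morphism with $\varphi^*\mathcal O(1)=L$, composed with a general projective transformation.

Let $\Sigma$ be the singular set of the union of $C$ and the lines of $\mathcal A$. By generality, $\varphi$ is étale over $\Sigma$, and the curves $\varphi^{-1}(\ell)$, $\ell\in\mathcal A$, and $A\times_{\mathbb P^2}\tilde C$ are smooth. They are connected by [FH79].

Let $S$ be the blow-up of $A$ at $I=\varphi^{-1}(\Sigma)$, with exceptional curves $E_i$. For $x\in\Sigma$ put $E_x=\sum_{\varphi(i)=x}E_i$. For $B\in\mathcal A\cup\{C\}$ let $D_B$ be the strict transform of $\varphi^{-1}(B)$. These curves are smooth, irreducible and disjoint.

Each line contains more than $N$ points of $\Sigma$, and $C\setminus\{o\}$ contains at least $4(N+1)\geq 72$. Hence
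$$2g(D_\ell)-2=e,\quad -D_\ell^2\ge17e,\qquad 2g(D_C)-2=14e,\quad -D_C^2\ge60e .$$
In all cases
$$-D_B^2>8g(D_B)-8.\tag{4}$$
No $D_B$ is hyperelliptic. Indeed, the canonical bundle of $D_\ell$ is the restriction of $L$. That of $D_C$ is the restriction of $3L+(L-E_o)$, and $L-E_o$ is effective on $D_C$.

Let $Y$ be the contraction of all the $D_B$. It is simply connected, since $\pi_1(D_\ell)\to\pi_1(S)=\pi_1(A)$ is onto by the Lefschetz theorem. The following notion records what the topology of $Y$ retains of this construction.

**Definition 3.2.** A *model* consists of

- a birational morphism $\rho:S'\to A'$ from a smooth projective surface to an abelian surface, with total exceptional divisors $E_i$ indexed by $I$;
- disjoint smooth irreducible curves $D_B\subseteq S'$, $B\in\mathcal A\cup\{C\}$, not contracted by $\rho$.

We require that $D_B\cdot E_i=\operatorname{mult}_{\varphi(i)}B$, and that $\Gamma_B:=\rho(D_B)$ be numerically equivalent to $(\deg B)L'$ for a class $L'$ with $L'^2=e$.

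Infinitely near centres are allowed, and $A'$ need not be $A$.

## 4 Proofs of the results

### 4.1 Background

#### 4.1.1 Kähler contractions

The following is a form of Fujiki's criterion [Fuj83]. We include a proof.

**Lemma 4.1.** *Let $\pi:S\to X$ contract disjoint reduced irreducible curves $D_j$ on a smooth projective surface, with $H^1(D_j,\mathcal O(-nD_j))=0$ for all $n\ge1$. Suppose that $M=A+\sum a_jD_j$, with $A$ an ample $\mathbb Q$-divisor and $a_j\in\mathbb Q_{>0}$, has a multiple which is unitary flat on every $D_j$. Then $X$ is Kähler.*

*Proof.* We may assume that $A$ and the $a_j$ are integral and that $M$ itself is unitary flat on the $D_j$. Put $x_j=\pi(D_j)$. By the theorem on formal functions, $(R^1\pi_*\mathcal O_S)_{x_j}=H^1(D_j,\mathcal O_{D_j})$. The exponential sequence then shows that a line bundle trivial on $D_j$ is trivial near $D_j$. Flat bundles extend from $D_j$ to a neighbourhood, so $M$ has a flat Hermitian metric near $D_j$.

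Give $A$ a metric with positive curvature $\omega$, and view it as a metric on $M$ off the $D_j$. Comparing the two metrics, we get $\omega=dd^cu$ on a punctured neighbourhood of $x_j$, with $u\to-\infty$ at $x_j$.

Embed this neighbourhood in $\mathbb C^m$ with $x_j=0$. Choose $c$ so that $u>\|\cdot\|^2-c+1$ near a small sphere. Inside the sphere, replace $u$ by the regularized maximum of $u$ and $\|\cdot\|^2-c$. This function is strictly plurisubharmonic, equals $u$ near the sphere, and equals $\|\cdot\|^2-c$ near $x_j$. Doing this for all $j$ gives a Kähler form on $X$. ∎

#### 4.1.2 Elliptic singularities and cones

We use the following facts on normal surface singularities.

- (F1) In a flat deformation, the sum of the geometric genera $p_g$ of the nearby singular points is at most the original $p_g$ [Elk78].
- (F2) A Gorenstein singularity with $p_g=0$ is a rational double point. Suppose instead that $p_g=1$, and let $d=-K^2$ on the minimal resolution. Then the embedding dimension is $\max(3,d)$. If $d\ge3$, then $\dim\mathfrak m^n/\mathfrak m^{n+1}=nd$ for $n\geq 1$. If moreover the exceptional curve is irreducible, then blowing up $\mathfrak m$ gives the minimal resolution, with reduced exceptional divisor [Lau77].

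The next lemma is Mumford's theorem [Mum73] with an explicit bound.

**Lemma 4.2.** *Let $D$ be a smooth non-hyperelliptic curve of genus $g\ge3$ on a smooth surface, with $-D^2>8g-8$. Its contraction is the cone over $D$ embedded by $\mathcal L=\mathcal O_D(-D)$. Every deformation of this cone is induced from the family of cones over nearby embedded curves.*

*Proof.* The first assertion holds because $\deg\mathcal L>4g-4$ [Gra62]. For the graded space $T^1$ of the cone, the following are proved in [Ste96, (1.4), (1.6), (1.9), (1.14)]:

- $T^1(k)=0$ for $k\ge1$ when $\deg\mathcal L>4g-4$;
- $T^1(-1)=H^0(N_K\otimes\mathcal L^{-1})$, where $N_K$ is the normal bundle of the canonical curve;
- $T^1(-1)=0$ implies $T^1(k)=0$ for $k\le-2$;
- $T^1(0)$ is a quotient of the tangent space to the Hilbert scheme at $D$.

The canonical ideal is generated in degrees at most $4$. So $N_K$ embeds in a sum of bundles $K_D^{j}$ with $j\le4$, and hence $T^1(-1)=0$. The Hilbert scheme is smooth at $D$, since $H^1(\mathcal L)=0$. Nearby curves are projectively normal with the same Hilbert function, so their cones form a flat family. This family has a smooth base and a surjective Kodaira–Spencer map, so it is versal. ∎

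### 4.2 Idea of the proof

In each example we show that the contracted curves remain in the same relative position: after a deformation in the first, and after a homeomorphism in the second. A projective or algebraic structure then yields a relation between points of one curve, and the constructions exclude that relation. The three propositions below are proved in Subsections 4.3–4.5.

When proving that all small deformations have some property, we may assume that the base is a polydisc. Indeed, pull the family back to a resolution of the reduced base, and use compactness of the fibre over $0$.

**Proposition 4.3.** *Let $\mathcal X\to B$ be a deformation of $X_p$ over a polydisc. After shrinking $B$ the following hold.*

1. *There is a simultaneous resolution $\mathcal S\to\mathcal X$ with central fibre $S$, obtained from $\mathbb P^2\times B$ by successively blowing up sections indexed by $I$. The curves contracted by $S_b\to X_b$ are disjoint deformations $D_{G,b}$ of the $D_G$.*
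2. *There are $g_b\in\mathrm{PGL}_3(\mathbb C)$, continuous in $b$ and with $g_0=\mathrm{id}$, such that the image of $D_{G,b}$ in $\mathbb P^2$ is $g_bG$ for every $G\in\mathcal G$.*

**Proposition 4.4.** *If an algebraic variety is homeomorphic to $Y$, then the minimal resolution of its normalization is a model, and the curves contracted by this resolution are the $D_B$.*

**Proposition 4.5.** *Let $Z$ be a divisor on a model such that $\mathcal O(Z)$ is trivial on $D_C$. Then $Z\cdot E_o=0$.*

*Proof of assertion 2 of Theorem 2.4.* There is exactly one centre over each of $z,\bar z$; we denote these centres by the same letters. All centres on $C_1$ or $C_2$ other than $z,\bar z,p$ lie over real points.

Begin with a real point $p=p_0$, so that $S$ is defined over $\mathbb R$. Choose an ample class $A_0=aH-\sum m_iE_i$ invariant under conjugation; then $m_z=m_{\bar z}$. By openness of ampleness, there is $\varepsilon>0$ such that
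$$A_s=A_0+s(E_z-E_{\bar z})$$
is ample for all rational $s$ with $|s|<\varepsilon$ and all $p$ near $p_0$.

Put $a_G=A_0\cdot D_G/d_G>0$ and $M_s=A_s+\sum a_GD_G$. Then $M_s$ has degree zero on every $D_G$. So a multiple of it is unitary flat on all the smooth $D_G$. On the nodal curve,
$$\lambda(M_s|_{D_{C_1}})=2s\lambda(z)-(m_p+a_{C_1})\lambda(p).$$
Now $\lambda(z)\ne0$, and $\lambda(p)$ takes all small real values as $p$ varies near $p_0$. So this expression vanishes for some small rational $s\ne0$ and some non-real $p$. Lemma 4.1 applies. ∎

*Proof of assertion 3 of Theorem 2.4.* Use Proposition 4.3, and let $y_i(b)\in\mathbb P^2$ be the image of $E_{i,b}$, moved by $g_b^{-1}$. If $i\ne p$, then $y_i(b)$ lies on two members of $\mathcal G$, so it is constant by continuity. The point $p'=y_p(b)$ is close to $p$, so it is a non-real smooth point of $C_1$.

Suppose that $X_b$ has an ample bundle. Its pull-back $aH-\sum m_iE_{i,b}$ is trivial on all the $D_{G,b}$, and $m_p>0$. Restricting to $C_2$ gives
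$$aH\sim m_zz+m_{\bar z}\bar z+(\text{real points}).$$
Subtracting the conjugate relation gives $(m_z-m_{\bar z})(z-\bar z)\sim0$. By Lemma 2.3(c), $m_z=m_{\bar z}$. Restricting to $C_1$ now gives
$$aH\sim m_pp'+m_z(z+\bar z)+(\text{real points}).$$
Applying $\lambda$ gives $m_p\lambda(p')=0$, a contradiction. ∎

*Proof of Corollary 1.5.* Take $X\times\mathbb P^{n-2}$, with $X$ as in Theorem 1.3. Its projection $f$ to $X$ satisfies $f_*\mathcal O=\mathcal O$ and $R^1f_*\mathcal O=0$. So every deformation $\mathcal Z$ of the product maps to a deformation $\mathcal X$ of $X$ [KM92, Proposition 11.4]. The maps $Z_b\to X_b$ are flat for small $b$, by the fibrewise criterion. If $Z_b$ were projective, they would give an injective holomorphic map from $X_b$ to a Hilbert scheme of $Z_b$. Then $X_b$ would be projective. ∎

*Proof of Theorem 1.4.* Take an ample divisor on $S$ and add positive rational multiples of the $D_B$ to make its degree zero on each of them. By (4) and Lemma 4.1, $Y$ is Kähler.

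By (4) and Lemma 4.2, every deformation of $Y$ is, near each singular point, a family of cones. Blowing up the vertices gives a smooth proper family together with smooth families of exceptional curves. By Ehresmann's theorem all nearby fibres are homeomorphic to $Y$.

Suppose that an algebraic variety is homeomorphic to $Y$. Let $Y'$ be its normalization and $S'\to Y'$ the model given by Proposition 4.4. As in [Sch99] and [Mon12], we test algebraicity using a curve which avoids a singular point.

Choose an affine neighbourhood $U\subseteq Y'$ of the image of $D_C$, and a component $F$ of $E_o$ which meets $D_C$. The rational curve $F$ is not contracted in $Y'$. So some regular function $h$ on $U$ is non-constant on $F$. Let $Z$ be the polar divisor of $h$ on $S'$.

The divisor $Z$ is disjoint from $D_C$. It is nef, because it is linearly equivalent to the zero divisor of $h$, with which it shares no component. It meets $F$, because $h|_F$ has a pole, and it does not contain $F$. Hence $Z\cdot E_o\ge Z\cdot F>0$, which contradicts Proposition 4.5. ∎

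### 4.3 Proof of Proposition 4.3

**Step 1: the singularities persist.** The count below is of the same kind as the obstructions to smoothing in [Pin74] and [Wah81].

Let $k=|\mathcal G|$. For small $b$, the surface $X_b$ is normal and Gorenstein. It is the union of compact Stein pieces $Z_{G,b}$, cut out by small balls around the original singular points, and of a smooth manifold with boundary $\Omega$. Here $\Omega$ is diffeomorphic to the complement of a regular neighbourhood of $D$ in $S$. Let $\tilde X_b$ be the minimal resolution of $X_b$, and let $r$ be the number of its exceptional curves.

Since $S$ is simply connected and the $D_G$ are disjoint and negative, $H_1(\Omega,\mathbb Q)=0$. For the same reason the intersection form on $H_2(\Omega,\mathbb Q)$ has rank $b_2(S)-k$. The exceptional curves of $\tilde X_b$ are disjoint from $\Omega$ and have negative definite intersection matrix. So
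$$b_2(\tilde X_b)\ge b_2(S)-k+r.\tag{5}$$

Let $M$ be the preimage of $Z_{G,b}$ in $\tilde X_b$. Since $Z_{G,b}$ is Stein and the exceptional set is a curve, $H^3(M,\mathbb Q)=0$. By duality $H_1(\partial M,\mathbb Q)\to H_1(M,\mathbb Q)$ is onto. Mayer–Vietoris now gives $b_1(\tilde X_b)=0$.

By (F1), each $Z_{G,b}$ has at most one non-rational point, and such a point has $p_g=1$. Let $d'_G$ be its invariant $-K^2$, and put $d'_G=0$ if there is no such point. Let $\delta$ be the number of $G$ for which there is none. By (F2) and semicontinuity of embedding dimension, $d'_G\le d_G$.

The numbers $\chi(\mathcal O_{X_b})$ and $K_{X_b}^2$ are constant. Hence
$$\chi(\mathcal O_{\tilde X_b})=\chi(\mathcal O_S)+\delta,\qquad K_{\tilde X_b}^2=K_S^2+\sum_G(d_G-d'_G).$$
Noether's formula gives
$$b_2(\tilde X_b)=b_2(S)+12\delta-\sum_G(d_G-d'_G).$$
Combining this with (2), (5) and $r\ge k-\delta$, we get
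$$15\delta\le\sum_G(d_G-d'_G)\le12\delta+k-r\le13\delta .$$
So $\delta=0$, $r=k$, and $d'_G=d_G$ for all $G$. Thus each $Z_{G,b}$ has exactly one singular point, and by (F2) its Hilbert–Samuel function does not depend on $b$.

**Step 2: simultaneous resolution.** The singular points in the $Z_{G,b}$ form an analytic set which is finite and bijective over the smooth base $B$. So they form a section. The Hilbert–Samuel function is constant along it, so blowing up these sections is flat over $B$ and commutes with passing to fibres.

By (F2) the central fibre of the blow-up $\mathcal S$ is $S$. Hence $\mathcal S\to B$ is smooth, and its exceptional divisors are flat deformations of the $D_G$. A $(-1)$-curve extends to nearby fibres [Kod63b] and can be contracted in the family, and $\mathbb P^2$ is rigid. So $\rho$ extends to a sequence of blow-ups $\mathcal S\to\mathbb P^2\times B$. This proves assertion 1.

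**Step 3: the cubics do not move.** Let $G_b$ be the cubic which is the image of $D_{G,b}$. Its multiplicities at the centres are those of $G$, so $D_{G,b}\cong G_b$. Since the $D_{G,b}$ are disjoint,
$$G'_b|_{G_b}=\sum_{i\in I(G)\cap I(G')}E_{i,b}|_{D_{G,b}} .$$
By (1), if $G,G',G''$ are collinear then $G'_b$ and $G''_b$ cut the same divisor on $G_b$. So $G_b,G'_b,G''_b$ are collinear. For small $b$, Lemma 2.2 gives $T_b\in\mathrm{PGL}(V)$ with $T_bG=G_b$ for all $G\in\mathcal G$. It is continuous in $b$, and $T_0=\mathrm{id}$.

Let $v:\mathbb P^2\to\mathbb P(V^*)$ be the Veronese map, which sends a point to the hyperplane of cubics through it. Let $T_b^\vee$ be the action of $T_b$ on hyperplanes. Each $x_j$, $1\le j\le28$, is a centre lying on nine independent members of $\mathcal G$. Their deformations pass through the deformed centre. Therefore $T_b^\vee v(x_j)\in v(\mathbb P^2)$.

If $Q$ is a quadric containing $v(\mathbb P^2)$, then $Q\circ T_b^\vee\circ v$ is a sextic form vanishing at $x_1,\dots,x_{28}$, so it is zero. The Veronese surface is cut out by quadrics, so $T_b^\vee$ preserves it. Thus $T_b$ is induced by an automorphism $g_b$ of $\mathbb P^2$. This proves assertion 2. ∎

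### 4.4 Proof of Proposition 4.4

Outside finitely many points $Y$ is a $4$-manifold, and its links are connected. So no closed set of real dimension at most two disconnects a connected open subset of $Y$. A variety homeomorphic to $Y$ is therefore locally analytically irreducible, and hence homeomorphic to its normalization $Y'$. Let $h:Y\to Y'$ be a homeomorphism.

A point of a normal surface is smooth iff its local fundamental group is trivial [Mum61]. This group determines the weighted dual graph of the minimal good resolution, including the genera, except for cyclic quotient singularities and cusps [Neu81]. Our local groups are central extensions of surface groups of genus at least three, so neither exception occurs. Thus the minimal resolution $S'$ of $Y'$ has disjoint smooth exceptional curves $D'_B$, with the same genera and self-intersections as the $D_B$. It is smooth and complete, hence projective.

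**Step 1: cohomology.** Choose closed tubular neighbourhoods $N_B$, $N'_B$ of $D_B$, $D'_B$ with $h(N_B\setminus D_B)\subseteq N'_B\setminus D'_B$. The isomorphism of local fundamental groups preserves their centres, which are generated by the meridians. It therefore descends to an isomorphism $\pi_1(N_B)\to\pi_1(N'_B)$. Both neighbourhoods are aspherical, so $h|_{\partial N_B}$ extends to a homotopy equivalence $N_B\to N'_B$.

We obtain a continuous map $f:S\to S'$ of degree $\pm1$ with $f_*[D_B]=\pm[D'_B]$. In the same way we obtain a map of degree $\pm1$ from $S'$ to $S$. Such maps are surjective on homology, and the groups are finitely generated. So $f$ induces an isomorphism of integral cohomology rings. Its degree is $+1$, since $D_B^2$ and $D_B'^2$ are both negative. Thus $f$ induces an isometry $\theta:H^2(S,\mathbb Z)\to H^2(S',\mathbb Z)$.

**Step 2: the Albanese map.** We have $b_1(S')=4$, and $\bigwedge^4H^1(S',\mathbb Z)\to H^4(S',\mathbb Z)$ is an isomorphism. So the Albanese map $\rho:S'\to A'$ is a birational morphism to an abelian surface.

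On both $S$ and $S'$, the lattice $H^2$ is the orthogonal sum of $H^1\cdot H^1$ and the lattice with basis the total exceptional divisors. The isometry $\theta$ respects these sums. The second summand has form $-\mathrm{Id}$, so after indexing we have $\theta E_i=\pm E'_i$.

Write $\theta[D_B]=\epsilon_B[D'_B]$ and $\theta L=\rho^*L'$. The curve $\rho(D'_B)$ has class $\epsilon_B(\deg B)L'$. These classes are effective and non-zero, so all the $\epsilon_B$ are equal. Replacing $\theta$ by $-\theta$ if necessary, we may assume that they equal $1$.

Finally, each $E_i$ has positive intersection with some $D_B$, while $E'_i\cdot D'_B\ge0$. Hence $\theta E_i=E'_i$, and $S'$ is a model. ∎

### 4.5 Proof of Proposition 4.5

**Step 1: the lines come from a map to the plane.** The class $L'$ is effective with positive square, so it is ample. For $\ell\in\mathcal A$, all multiplicities of $\Gamma_\ell$ at the centres are at most one, so $\Gamma_\ell\cong D_\ell$. If distinct lines $\ell_1,\ell_2$ meet at $x$, disjointness of their curves in $S'$ gives
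$$\Gamma_{\ell_2}|_{\Gamma_{\ell_1}}=E_x|_{D_{\ell_1}} .$$

Let $\ell_1,\ell_2,\ell_3$ be concurrent. Then $\Gamma_{\ell_2}$ and $\Gamma_{\ell_3}$ cut the same divisor on $\Gamma_{\ell_1}$. The restriction $\operatorname{Pic}^0(A')\to\operatorname{Pic}(\Gamma_{\ell_1})$ is injective by Kodaira vanishing. Hence $\Gamma_{\ell_2}\sim\Gamma_{\ell_3}$, and by symmetry all three curves are linearly equivalent. Since two of them cut the same divisor on the third, they lie in a pencil. In an anchored set any two points are joined by a chain of collinear triples. So all the $\Gamma_\ell$ lie in one linear system.

Conversely, suppose that three of the $\Gamma_\ell$ have a common point. That point is a centre $i$, because the $D_\ell$ are disjoint. Then the three lines pass through $\varphi(i)$. So three non-concurrent lines give three curves without a common point, and these are not in a pencil.

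By Lemma 2.2, $\ell\mapsto\Gamma_\ell$ extends to a linear embedding of the dual plane, whose image is a net without base points. This net defines a finite morphism $\varphi':A'\to\mathbb P^2$ of degree $e$ with $\varphi'^*\ell=\Gamma_\ell$ for all $\ell\in\mathcal A$.

**Step 2: $\Gamma_C=\varphi'^*C$.** Let $x$ be one of the seventeen points of (A2), lying on $\ell_1$ and $\ell_2$. Both divisors $\rho^*\varphi'^*\ell_j$ contain $E_x$. So $E_x$ maps to $x$. Moreover the equation of $C$ lies in the ideal generated by those of $\ell_1,\ell_2$, so $\rho^*\varphi'^*C$ contains $E_x$.

The seventeen divisors $E_x$ have disjoint supports. Hence $\rho^*\varphi'^*C-\sum_xE_x$ is effective. Its intersection number with $D_C$ is $16e-17e<0$. So $\Gamma_C$ is a component of $\varphi'^*C$, and the two are equal because they have the same numerical class. We obtain a finite map $\psi:D_C\to\tilde C$.

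**Step 3: the centres over the node.** Near $\varphi'^{-1}(o)$ write $\Gamma_C=B_1+B_2$, where $B_1,B_2$ are the pull-backs of the two branches of $C$. Their total intersection number is $e$. Their strict transforms are disjoint, because $D_C$ is smooth. So
$$e=\sum_i\operatorname{mult}_i(B_1)\operatorname{mult}_i(B_2),$$
where $i$ runs over the centres above $\varphi'^{-1}(o)$.

For these centres $\operatorname{mult}_i(B_1)+\operatorname{mult}_i(B_2)=D_C\cdot E_i\le2$. Equality can hold only for the $e$ indices with $\varphi(i)=o$. Thus all of these indices occur in the sum, with both multiplicities equal to one. Consequently
$$\psi_*(E_i|_{D_C})=\nu\qquad\text{whenever }\varphi(i)=o.$$

For any other $i$ with $D_C\cdot E_i\ne0$, the point $\varphi(i)$ lies on some $\ell\in\mathcal A$. Then $\rho(E_i)\in\Gamma_\ell$, so $\psi_*(E_i|_{D_C})$ is a point of $C\cap\ell$.

**Step 4: the relation.** Write $Z\sim\rho^*M-\sum m_iE_i$, where $m_i=Z\cdot E_i$. Move $M$ so that its support avoids $\varphi'^{-1}(o)$. By the projection formula,
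$$\psi_*(\rho^*M|_{D_C})=(\varphi'_*M)|_{\tilde C},$$
which is a multiple of $H$. Pushing forward the relation $Z|_{D_C}\sim0$ therefore shows that $(Z\cdot E_o)\,\nu$ lies in the span of $H$ and the points of $C$ on lines of $\mathcal A$. By (A4), $Z\cdot E_o=0$. ∎
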